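# The stable Bernstein theorem fails for anisotropic minimal surfaces in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete, two-sided, stable, non-flat immersed surface in $\mathbb R^3$ that is stationary for an explicit even, real-analytic, uniformly elliptic integrand. Such surfaces exist for a $C^2$-open set of integrands. This answers the anisotropic stable Bernstein question in $\mathbb R^3$ in the negative. We also show that interior curvature and area estimates fail for stable immersed discs, and that Euclidean volume growth fails for stable anisotropic minimal hypersurfaces in every dimension $n\ge2$.

## 1. Introduction

An *elliptic integrand* is a smooth, positive, positively one-homogeneous function $F$ on $\mathbb R^3\setminus\{0\}$ such that $\Psi(\nu)=D^2F(\nu)|_{\nu^\perp}$ is positive definite for all $\nu\in\mathbb S^2$. Let $X$ be an immersed surface with unit normal $\nu$ and shape operator $A=d\nu\circ dX^{-1}$. It is *$F$-minimal*, that is, stationary for $\int F(\nu)$, if $\operatorname{tr}(\Psi A)=0$. It is *stable* if in addition
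$$
Q_F(u)=\int \langle\Psi\nabla u,\nabla u\rangle-\operatorname{tr}(\Psi A^2)\,u^2\ \ge 0\qquad\text{for all }u\in C_c^\infty. \tag{1.1}
$$

For the area integrand, complete two-sided stable minimal immersions in $\mathbb R^3$ are planes. This is the theorem of Fischer-Colbrie–Schoen [FS], do Carmo–Peng [dCP] and Pogorelov [P]. Its local form is Schoen's curvature estimate [S], which needs no area bound. For other elliptic integrands, flatness is known under additional hypotheses:

* for entire graphs (Jenkins [J]);
* under quadratic area growth (White [W]);
* for $F$ close to area in $C^2$ (Lin [L]; see also Colding–Minicozzi [CM]);
* when $\max\lambda_{\max}(\Psi)<8\min\lambda_{\min}(\Psi)$ (De Rosa–Halavati–Wang [DHW, Theorem 5.2]).

The difficulty is to bound the area. De Philippis, De Rosa and Hirsch [DDH] did this near a boundary curve lying on a convex surface, by showing that the area blow-up set is empty. They deduced boundary curvature estimates for general even $F$.

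Chodosh and Li state the general problem as two questions [CL, Questions 1 and 2]. Is every complete two-sided stable $F$-minimal immersion $M^n\to\mathbb R^{n+1}$ flat? Do its intrinsic balls of radius $r$ have volume at most $Cr^n$? For $n\ge3$ there are non-flat minimizers (Morgan [Mo], Mooney–Yang [MY]), and these have Euclidean volume growth. Flatness holds for $n\le5$ when $F$ is $C^4$-close to area [CL, LX]. For general $F$, the first question has remained open for $n=2$, and no counterexample to the second was known.

We answer both questions. For $0<\delta<1/2$ put
$$
F_\delta=F^1+F^2+F^3,\qquad F^i(\nu)=\Big(\nu_i^2+\delta^2\sum_{j\ne i}\nu_j^2\Big)^{1/2}.
$$
This integrand is even, real-analytic and elliptic. Its energy is the sum of the areas in three flat metrics.

**Theorem 1.** *There is $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, and let $F$ be $F_\delta$ or any elliptic integrand sufficiently close to $F_\delta$ in $C^2(\mathbb S^2)$.*

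**(a)** *There is a complete, two-sided, stable, non-flat $F$-minimal immersion $\mathbb R^2\to\mathbb R^3$ with bounded second fundamental form. For some $c,\alpha>0$, its intrinsic balls of radius $r\ge1$ about a fixed point have area at least $cr^{2+\alpha}$.*

**(b)** *There are stable $F$-minimal immersions $X_k$ of the closed disc into the closed unit ball, with $|X_k|=1$ on the boundary and $X_k(0)=0$, such that*
$$
|A_k|(0)\to\infty\qquad\text{and}\qquad \operatorname{Area}\{|X_k|<t\}\to\infty\quad\text{for every }t>0 .
$$

**Corollary 2.** *For every $n\ge2$ there are an even, real-analytic, elliptic integrand on $\mathbb R^{n+1}$ and a complete, two-sided, stable, stationary immersed hypersurface whose intrinsic volume growth is at least $cr^{n+\alpha}$, with $\alpha>0$.*

The surfaces are immersed, as in the questions above. We do not claim that the surface in (a) is proper or embedded, and the embedded problem is not settled here.

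**Outline.** We choose the Gauss map first and find the surface afterwards. Stability depends only on the Gauss map, and for a given Gauss map the $F$-minimal surface equation is linear. Section 3 constructs a branched covering $\nu:\Sigma\to\mathbb S^2$ with two properties for small $\delta$.

1. Every $F$-minimal surface with Gauss map $\nu$ is stable (Section 4). The preimages of $\pm e_1,\pm e_2,\pm e_3$ are tied together in binary trees by nearby branch points. This acts like a Dirichlet condition at these preimages.
2. Every such surface is much smaller on a given region of $\Sigma$ than on some nearby region (Section 5). This comes from the rigidity of the cube, which is the limiting Wulff shape.

In Section 6 we find immersions of large discs in $\Sigma$ whose differential has size about one near the boundary. By the second property they collapse in the interior, so their curvature blows up.

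## 2. The Gauss map as a coordinate

Let $g$ be the round metric and $d\sigma$ its area element. Let $T=(\operatorname{tr}\Psi)g-\Psi$ be the cofactor tensor of $\Psi=\nabla^2F+Fg$. Since $\Psi$ is a Codazzi tensor, $T$ is divergence free. Hence
$$
\mathcal Lh=T:(\nabla^2h+hg)=\operatorname{div}(T\nabla h)+(\operatorname{tr}T)h
$$
is formally self-adjoint.

Let $X$ be an immersion whose Gauss map is a local diffeomorphism outside a discrete set. Off that set we pull back $g$, $T$ and $\mathcal L$ by $\nu$. The support function $h=X\cdot\nu$ satisfies $X=\nabla h+h\nu$ and $\nabla^2h+hg=A^{-1}$. An invertible $2\times2$ matrix is trace free exactly when its inverse is. So $X$ is $F$-minimal exactly when $A^{-1}$ is trace free with respect to the metric $\Psi$, that is, when $\mathcal Lh=0$.

In that case Cayley–Hamilton gives $A\Psi A=|\det A|\,T$, and (1.1) becomes
$$
Q_F(u)=\int \big(T(\nabla u,\nabla u)-(\operatorname{tr}T)u^2\big)\,d\sigma=-\int u\,\mathcal Lu\,d\sigma \tag{2.1}
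$$
for $u$ supported off the discrete set. Points have zero capacity, so these $u$ suffice to test stability.

Each coordinate function of an $F$-minimal immersion satisfies $\operatorname{tr}(\Psi\operatorname{Hess}X_i)=0$ in the induced metric. It therefore obeys the maximum principle, also across critical points of $\nu$.

**Charts.** Extend functions one-homogeneously and write $\hat h(x,y)=h(x,y,1)$. We use this notation locally on covers of the sphere as well. For a support function, $D\hat h=(X_1,X_2)$. Polarizing the identity $\det D^2\hat h=(1+x^2+y^2)^{-2}\det(\nabla^2h+hg)$ gives
$$
u\,\mathcal Lh\,d\sigma=\hat u\,\big(\hat F_{yy}\hat h_{xx}-2\hat F_{xy}\hat h_{xy}+\hat F_{xx}\hat h_{yy}\big)\,dx\,dy. \tag{2.2}
$$
Thus in any affine chart $\mathcal Lh=0$ is an elliptic equation without lower-order terms. Signed permutations of the coordinates preserve $F_\delta$. We use them to move any of the points $\pm e_i$ to $e_3$.

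Let $\mathcal F_\delta$ be the set of elliptic integrands with $(1-\delta)\Psi_{F_\delta}\le\Psi_F\le(1+\delta)\Psi_{F_\delta}$. It is a $C^2$-neighbourhood of $F_\delta$. Let $\Gamma_i=\mathbb S^2\cap\{\nu_i=0\}$ and $\Gamma=\Gamma_1\cup\Gamma_2\cup\Gamma_3$, and put $G(s,t)=\sqrt{1+s^2+t^2}$.

**Lemma 3.** *The following hold as $\delta\to0$, uniformly for $F\in\mathcal F_\delta$.*

1. *$T\,d\sigma$ converges weakly to $2\,\tau\otimes\tau\,d\mathcal H^1|_\Gamma$, where $\tau$ is the unit tangent of $\Gamma$.*
2. *On $\mathbb S^2\setminus\Gamma$, $\delta^{-2}\Psi$ converges locally uniformly to a smooth positive definite tensor.*
3. *On $\{x\neq0\}$, the Hessian of $(x,\eta)\mapsto\delta^{-1}\hat F(x,\delta\eta)$ converges locally uniformly to $D^2G$.*
4. *On $[-1,1]^2$ we have $\det D^2\hat F\ge c\hat F_{xx}\hat F_{yy}$ and $\int_{-1}^1\hat F_{xx}\,dx\le C$. Where also $|y|\le\delta$, we have $\hat F_{yy}\ge c/\delta$.*

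*Proof.* It suffices to treat $F_\delta$. Take $\Gamma_i$ as the equator. The tensor $\Psi_{F^i}$ has eigenvalue $\delta^2/(F^i)^3$ along meridians and $\delta^2/F^i\le\delta$ along parallels. As a function of latitude, the first eigenvalue converges to twice the Dirac mass at $0$. This gives (1) and (2).

Next,
$$
\hat F_\delta(x,y)=\delta G(x/\delta,y)+\delta G(x,y/\delta)+G(\delta x,\delta y).
$$
Locally in $\{x\ne0\}$ the first and third terms have Hessian $O(\delta^2)$. This gives (3).

If $\min(|s|,|t|)\le1$, then
$$
\frac{G_{st}^2}{G_{ss}G_{tt}}=\frac{s^2t^2}{(1+s^2)(1+t^2)}\le\frac12 .
$$
So each of the three terms satisfies $\hat F_{xy}^2\le\frac12\hat F_{xx}\hat F_{yy}$ on $[-1,1]^2$, and by Cauchy–Schwarz so does their sum. The integral bound in (4) follows from $|DF_\delta|\le3$. The last bound comes from the second term. ∎

## 3. Construction of the Gauss map

Let $p_0,\dots,p_5$ be $e_1,e_2,e_3,-e_1,-e_2,-e_3$, with indices modulo $6$. Let $I_j$ be the quarter circle from $p_j$ to $p_{j+1}$. The Jordan curve $J=\bigcup I_j$ bounds two closed discs $H_0$ and $H_1$. The six remaining edges of $\Gamma$ form the triangles $p_0p_2p_4\subset H_0$ and $p_1p_3p_5\subset H_1$.

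Fix $0<\varepsilon<1/4$. Let $q_j^-,q_j^+\in I_j$ be the points at distance $\arctan\varepsilon$ from $p_j$ and $p_{j+1}$ respectively. Choose pairwise disjoint closed topological discs $D_j$ such that $D_j\cap\Gamma$ is a subarc of the interior of $I_j$. Choose them so that there are orientation-preserving identifications
$$
(D_j,\ D_j\cap\Gamma,\ q_j^\pm)\cong(\{|w|\le2\},\ [-2,2],\ \pm1).
$$

**A regular covering.** Let $\Sigma$ be the hyperbolic plane, tiled by regular hexagons with angles $\pi/5$. Map one hexagon homeomorphically onto $H_0$, sending its vertices to the midpoints of the $I_j$. Extend by reflection, using a topological reflection of $\mathbb S^2$ in $J$.

This gives a branched covering $\nu_0:\Sigma\to\mathbb S^2$, invariant under a cocompact group $\mathcal G$. It has local degree $5$ at the vertices and is unbranched elsewhere. Each edge of the tiling contains exactly one preimage of $\{p_0,\dots,p_5\}$. We call these preimages *nodes*.

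Each component $U$ of $\nu_0^{-1}(D_j)$ is a disc around one vertex. Its boundary covers $\partial D_j$ five times and meets each of the ten edges at that vertex once.

**Splitting the branch points.** Let
$$
P(z)=\tfrac18(15z-10z^3+3z^5),\qquad\text{so that}\qquad P'=\tfrac{15}8(1-z^2)^2,\quad P(\pm1)=\pm1 .
$$
Then $P^{-1}\{|w|\le2\}$ is a closed disc, and $P^{-1}[-2,2]$ is a tree with ten ends on its boundary. The tree has two vertices $\pm1$ of valence six, joined by the edge $[-1,1]$.

Three of the arms at $1$ map onto $[1,2]$, and three of the arms at $-1$ map onto $[-2,-1]$. We call these the two *triples*. At each vertex, the two arms next to $[-1,1]$ belong to the triple. So on each side of $[-1,1]$ we get a pair of consecutive ends, one from each triple. The triples occur in opposite cyclic order in these two pairs. Hence every pair of consecutive ends is the image of one of these two pairs under a deck transformation of the boundary covering.

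A *marking* is a choice of two consecutive edges at each vertex of the tiling. Given a marking, replace $\nu_0$ on each $U$ by a copy of $P$ with the same boundary values. By the previous paragraph we can place the copy so that **one marked edge belongs to each triple**. We fix these replacements $\mathcal G$-equivariantly, one for each choice of a vertex and a marked pair.

The result is a branched covering $\nu:\Sigma\to\mathbb S^2$. All its branch points have local degree $3$ and lie over the $q_j^\pm$. Let $d$ be the length metric of $\nu^*g$, and let $B_R(v)$ denote its open balls. This metric is complete and proper, and every point is at distance less than $1$ from a node. For every marking we have the following properties.

* **(C1)** Each component of $\nu^{-1}(D_j)$ has degree $5$. Each component of $\nu^{-1}(I_j)$ is a finite tree of length $5\pi/2$.
* **(C2)** Call the closure of a component of $\Sigma\setminus\nu^{-1}(J)$ a *tile*. Each tile maps homeomorphically onto $H_0$ or $H_1$. Any two tiles are joined by a chain in which consecutive tiles share a node.
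* **(C3)** For each $R$, the pairs $(B_R(v),\nu)$ with $v$ a node fall into finitely many isomorphism classes.

For (C2), note that $\nu^{-1}(J)$ arises from the edge graph of the tiling by splitting each vertex in two. So tiles correspond to hexagons, and the tiles of adjacent hexagons share a node. Property (C3) holds because $\mathcal G$ is cocompact and there are finitely many choices at each vertex.

**Lemma 4.** *There is a marking for which every node $v$ has two other nodes, its* children, *with the following properties.*

* *The node $v$ and its children are the endpoints of the three lifts, starting at one branch point $b(v)$, of the arc of length $\arctan\varepsilon$ from $\nu(b(v))$ to $\nu(v)$.*
* *The map $b$ is injective, and each node is a child of at most one node.*

*Proof.* Choose a point $o$ of the hyperbolic plane that is not equidistant from any two vertices. Orient each edge towards its endpoint farther from $o$. The edge length $\ell$ satisfies $\cosh(\ell/2)=\cos(\pi/6)/\sin(\pi/10)$.

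If an edge points to the vertex $V$, its perpendicular bisector separates $o$ from $V$. So the angle between this edge and the segment $Vo$ is less than the angle of parallelism $\theta$, where
$$
\sin\theta=1/\cosh(\ell/2)<\sin(\pi/5).
$$
Thus at most two edges point to $V$, and if there are two they are consecutive. At each vertex, mark a pair containing all incoming edges.

Let $v$ lie on an edge with head $V$. This edge is marked at $V$, so it belongs to a triple there. Let $b(v)$ be the branch point of that triple. Let the children of $v$ be the nodes on its other two edges. Those two edges are unmarked at $V$, so $V$ is their tail. Each edge has one tail and each triple has one marked edge, so the remaining claims follow. ∎

From now on $\nu$ is the covering given by this marking.

## 4. Stability

Formula (2.1) defines $Q_F$ on $\Sigma$ without reference to an immersion.

**Proposition 5.** *One can fix $\varepsilon$ so that the following holds for all sufficiently small $\delta$ and all $F$ sufficiently $C^2$-close to $F_\delta$. For every smooth $u$ with compact support in the complement of the branch points, $Q_F(u)\ge0$.*

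*Proof.* In Steps 1–4, $C$ denotes constants independent of $\varepsilon$, $\delta$ and $u$.

**Step 1: three round metrics.** Let $S_i$ be the linear map that multiplies the $i$-th coordinate by $1/\delta$. Let $\Sigma_i$ be $\Sigma$ with the round metric pulled back by $S_i\nu/|S_i\nu|$, and put $u_i=u/|S_i\nu|$. For example, in the chart $(x,\eta)$ of $\Sigma_2$ the function $u_2$ is represented by
$$
\hat u_2(x,\eta)=\hat u(x,\delta\eta).
$$
Since $\hat F^2(x,\delta\eta)=\delta G(x,\eta)$, the substitution $y=\delta\eta$ in (2.2), in both hemispheres, shows that
$$
Q_{F^2}(u)=\int_{\Sigma_2}|\nabla u_2|^2-2u_2^2 .
$$
The same holds for the other two indices. As $Q_F$ is linear in $F$,
$$
Q_{F_\delta}(u)=\mathcal E-3\mathcal M,\qquad \mathcal E=\sum_i\int_{\Sigma_i}\big(|\nabla u_i|^2+u_i^2\big),\qquad \mathcal M=\sum_i\int_{\Sigma_i}u_i^2 .
$$
We will show that $\mathcal M\le\mathcal E/4$.

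**Step 2: an inequality on the sphere.** Let $\Lambda_L$ be the union of the four meridian arcs
$$
\big\{(p+te_i)/\sqrt{1+t^2}:|t|\le L\big\},\qquad p\in\{\pm e_j:j\ne i\}.
$$
There is $L\ge1$ such that
$$
\int_{\mathbb S^2}\phi^2\le\frac15\int_{\mathbb S^2}\big(|\nabla\phi|^2+\phi^2\big)+L\int_{\Lambda_L}\phi^2\qquad\text{for all }\phi\in H^1(\mathbb S^2). \tag{4.1}
$$
Otherwise, let $L\to\infty$ and use Rellich's theorem and the trace theorem. We obtain $\phi$ with $\int\phi^2=1$ and $\int|\nabla\phi|^2\le4$ that vanishes on four full meridians. This is impossible, because a lune of angle $\pi/2$ has first Dirichlet eigenvalue $6$.

Fix this $L$, and assume $\delta<\varepsilon/(2L)$.

**Step 3: reduction to one number at each node.** In the chart at a node $v$, put
$$
\psi_v(\xi,\eta)=\hat u(\delta\xi,\delta\eta),\qquad(\xi,\eta)\in[-L,L]^2,
$$
and let $m_v$ be the mean of $\psi_v$. The corresponding squares in $\Sigma$ are disjoint and contain no branch points. Only finitely many $\psi_v$ are nonzero.

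We have
$$
\iint(\partial_\xi\psi_v)^2\,d\xi\,d\eta=\delta\iint_{|x|\le L\delta,\ |\eta|\le L}(\partial_x\hat u_2)^2\,dx\,d\eta ,
$$
and $\partial_\eta\psi_v$ is controlled by $u_1$ in the same way. On a bounded part of a chart, the flat Dirichlet integral of $\hat u_i$ is at most $C$ times the squared spherical $H^1$ norm of $u_i$ there. Hence $\sum_v\iint|D\psi_v|^2\le C\delta\mathcal E$. Set
$$
E_v=\int_{-L}^L\big(|\psi_v(0,t)-m_v|^2+|\psi_v(t,0)-m_v|^2\big)\,dt .
$$
The Poincaré and trace inequalities on the square give
$$
\sum_vE_v\le C\delta\,\mathcal E. \tag{4.2}
$$

Apply (4.1) to $\phi=(\sum u_i^2)^{1/2}$, where the sum runs over the fibres of $\Sigma_i\to\mathbb S^2$. This function satisfies $|\nabla\phi|^2\le\sum|\nabla u_i|^2$. The preimage of $\Lambda_L$ consists of coordinate axes of the squares above. Summing over $i$ and using (4.2), we get
$$
\mathcal M\le\Big(\frac15+C\delta\Big)\mathcal E+C\sum_vm_v^2. \tag{4.3}
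$$

**Step 4: comparing a node with its children.** Let $w$ be a child of $v$. After a signed permutation, $\nu(v)=e_3$ and $b(v)$ lies over $(x,y)=(\varepsilon,0)$.

In the chart $(x,\eta)$ of $\Sigma_2$, the other branch values are among $(1/\varepsilon,0)$, $(0,\pm\varepsilon/\delta)$ and $(0,\pm1/(\varepsilon\delta))$. None of them lies in the unit disc centred at $(\varepsilon,0)$. So the component $\mathcal D_v$ over this disc that contains $b(v)$ is a threefold cover, branched only at the centre. By Lemma 4 it contains $v$ and $w$.

Let $\varepsilon\le t\le1/2$ and $r=\sqrt{t^2+\varepsilon^2}$. The points over $(0,t)$ in the squares of $v$ and $w$ both lie on the circle of radius $r$ about $b(v)$. This circle is connected and has length $6\pi r$. Therefore
$$
|\psi_v(0,t)-\psi_w(0,t)|^2\le6\pi r\int_{\text{circle}}|D\hat u_2|^2 .
$$
Integrate against $dt/t$ and use $r\,dt/t\le2\,dr$. This gives
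$$
\log\frac1{2\varepsilon}\;|m_v-m_w|^2\le C\iint_{\mathcal D_v}|D\hat u_2|^2+\frac3\varepsilon(E_v+E_w).
$$
The sets $\mathcal D_v$ belonging to one branch value are disjoint, and there are twelve branch values. By (4.2) and $\delta<\varepsilon$,
$$
\sum_v\ \sum_{w\text{ child of }v}|m_v-m_w|^2\le\frac{C\,\mathcal E}{\log(1/2\varepsilon)} .
$$

Among the parent–child pairs, each node occurs exactly twice as a parent and at most once as a child. By the triangle inequality in $\ell^2$, the left side is at least $(\sqrt2-1)^2\sum_v m_v^2$. With (4.3),
$$
\mathcal M\le\Big(\frac15+C\delta+\frac C{\log(1/2\varepsilon)}\Big)\mathcal E .
$$
Fix $\varepsilon$ small. For all small $\delta$ we then have $\mathcal M\le\mathcal E/4$, so $Q_{F_\delta}(u)\ge\mathcal E/4$.

**Step 5: nearby integrands.** For fixed $\delta$ we have $\mathcal E\ge c_\delta\|u\|^2_{H^1(\Sigma,\nu^*g)}$. By (2.1),
$$
|Q_F(u)-Q_{F_\delta}(u)|\le C\|F-F_\delta\|_{C^2}\|u\|_{H^1(\Sigma,\nu^*g)}^2 .
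$$
The proposition follows. ∎

The number $\varepsilon$, and hence the covering $\nu$, is now fixed.

## 5. Rigidity

For a map $X$ and a node $v$, write $\omega_X(v)=\operatorname{diam}X(B_2(v))$.

**Proposition 6.** *There are $R>3$ and $\delta_1>0$ with the following property. Let $\delta<\delta_1$ and $F\in\mathcal F_\delta$. Let $v$ be a node, and let $X:B_R(v)\to\mathbb R^3$ be an $F$-minimal immersion with Gauss map $\nu$. Then*
$$
\omega_X(v)\le\tfrac12\max\{\omega_X(w):w\text{ a node},\ d(v,w)\le R-3\}.
$$

The smooth structure at the branch points may depend on $X$. At those points we use only continuity and the maximum principle.

*Proof.* Suppose there are counterexamples $X_n$ with $R_n\to\infty$ and $\delta_n\to0$. Translate the markings by elements of $\mathcal G$ and pass to a subsequence. We may then assume that the base node $v$ is fixed and that the marking at each vertex is eventually constant. So we can regard the $X_n$ as defined on an exhaustion of a single covering satisfying (C1) and (C2). We again call it $\nu:\Sigma\to\mathbb S^2$.

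Normalize so that $X_n(v)=0$ and the maximum in the statement equals $1$. Then $\omega_{X_n}(v)>1/2$, and the $X_n$ are locally uniformly bounded. We will show that a subsequence converges locally uniformly to a constant, which is a contradiction.

The support functions $h_n=X_n\cdot\nu$ satisfy $dh_n=X_n\cdot d\nu$. So they are locally uniformly Lipschitz for $d$, and we may assume $h_n\to h$ locally uniformly. Put $N=\nu^{-1}(\Gamma)$. We call a function on a subset of $\Sigma$ *linear* if it equals $a\cdot\nu$ there for a single vector $a$.

We use the following consequence of the interior $W^{2,p}$ estimates [GT, Chapter 9].

**(E)** If coefficient matrices $a_n$ converge locally uniformly to a smooth positive definite $a$, then uniformly bounded solutions of $a_n:D^2k_n=0$ subconverge in $C^1_{\rm loc}$ to a smooth solution of $a:D^2k=0$.

**Step 1: the limit equation on $N$.** Let $\phi$ be smooth and supported in a small disc without branch points. Then $\int h_n\mathcal L_n\phi\,d\sigma=0$. By Lemma 3(1),
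$$
\int_Nh\,(\phi''+\phi)\,d\mathcal H^1=0,
$$
where primes denote arclength derivatives. It follows that $h''+h=0$ on each arc of $N$ free of nodes and branch points, so $h$ is linear on each such arc. It also follows that at each node the four outgoing derivatives of $h$ sum to zero. (This is the quantum graph associated with a polytope in [SvH].)

**Step 2: branch points.** Consider a branch point, which we may assume lies over $(x,y)=(\varepsilon,0)$. Let $\mathcal D$ be the threefold cover of the disc $\{(x-\varepsilon)^2+\eta^2<\varepsilon^2/4\}$, branched at the centre. The map $(x,\eta)\mapsto(x,\delta_n\eta)$ lifts to a map $\mathcal D\to\Sigma$ taking the centre to our branch point. We choose the lifts to be independent of $n$ on the six arcs over $\{\eta=0\}$.

The functions $k_n(x,\eta)=\hat h_n(x,\delta_n\eta)$ are uniformly bounded on $\mathcal D$. By (2.2), Lemma 3(3) and (E), they subconverge away from the centre to a solution of
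$$
G_{\eta\eta}k_{xx}-2G_{x\eta}k_{x\eta}+G_{xx}k_{\eta\eta}=0 .
$$
Moreover $\partial_\eta k_n=\delta_n\,X_n\cdot e_2\to0$. Hence $k_\eta=0$, and then $k_{xx}=0$. The punctured cover is connected, so $k$ is a single affine function of $x$ on all of it.

Restricting to $\eta=0$, we see that $h$ is the same linear function on all six arcs at the branch point. Consequently **$h$ is linear on each tree in (C1).**

**Step 3: $h$ is linear on $\Sigma$.** Let $H$ be a tile, say over $H_0$. Let $c_j$ be the value of $h$ at its node over $p_j$.

For even $j$, the tile contains lifts of all four quarter circles from $p_j$ to $p_{j\pm1}$ and $p_{j\pm2}$. By Steps 1 and 2, $h$ is linear on each of them. For a linear function on a quarter circle, the initial derivative equals the terminal value. So the condition at the node reads
$$
c_{j+1}+c_{j+2}+c_{j+4}+c_{j+5}=0,\qquad j=0,2,4 .
$$
These equations say that any two of the three numbers $c_0+c_3$, $c_1+c_4$, $c_2+c_5$ have sum zero. So all three vanish. Hence $c_j=a_H\cdot p_j$ for some vector $a_H$, and $h=a_H\cdot\nu$ on $N\cap H$. Tiles over $H_1$ are treated in the same way, with odd $j$.

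Suppose $H$ and $H'$ share a node over $p_j$. Then they share initial segments of the arcs towards $p_{j-1}$ and $p_{j+1}$. So $a_H-a_{H'}$ is orthogonal to $p_{j-1},p_j,p_{j+1}$, and therefore vanishes. By (C2), all the $a_H$ equal one vector $a$.

Replace $X_n$ by $X_n-a$. Then $h=0$ on $N$. Each component of $\Sigma\setminus N$ is a copy of an open octant, whose closure lies in an affine chart. The maximum principle in that chart gives $h=0$ there too. By Lemma 3(2) and (E),
$$
h_n\to0\ \text{ locally uniformly on }\Sigma,\qquad X_n\to0\ \text{ locally uniformly on }\Sigma\setminus N. \tag{5.1}
$$

It remains to exclude concentration along $N$. We treat $w_n=X_n\cdot e_1$; the other coordinates are handled in the same way. Fix $\theta>0$.

**Step 4: barriers at the nodes.** We claim that each node is the centre of a closed coordinate square $Z$, of half-side at most $\varepsilon/2$, with the following property. For large $n$, no path in $Z\cap\{|w_n|>\theta\}$ joins two different sides of $Z$.

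If the node lies over $\pm e_1$, then in its chart $\pm w_n=\hat h_n-x\,\partial_x\hat h_n-y\,\partial_y\hat h_n$. The gradients are bounded and $h_n\to0$. So $|w_n|\le\theta$ on a small fixed square for large $n$, and the claim holds.

Otherwise we may assume that the node lies over $e_3$, so that $w_n=\partial_x\hat h_n$. Take $Z=[-\varepsilon/2,\varepsilon/2]^2$. Let $\chi\ge0$ be a smooth cutoff supported in $(-\varepsilon,\varepsilon)^2$ and equal to $1$ on $Z$. We drop the index $n$ from $\hat h$ and $\hat F$. Since $\det D^2\hat h\le0$, integration by parts gives
$$
\gamma_n:=\iint_Z|\det D^2\hat h|\le\frac12\iint\big(\chi_{xx}\hat h_y^2-2\chi_{xy}\hat h_x\hat h_y+\chi_{yy}\hat h_x^2\big).
$$
By (5.1) and bounded convergence, $\gamma_n\to0$.

The eigenvalues of $D^2\hat h$ relative to $D^2\hat F$ are $\pm(|\det D^2\hat h|/\det D^2\hat F)^{1/2}$. So Lemma 3(4) gives
$$
\hat h_{xy}^2\le C|\det D^2\hat h|,\qquad \hat h_{xx}^2\le C\,\frac{\hat F_{xx}}{\hat F_{yy}}\,|\det D^2\hat h| .
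$$
The first inequality shows that $\iint_Z|\partial_yw_n|\to0$. The second, with Cauchy–Schwarz and Lemma 3(4), shows that
$$
\frac1{\delta_n}\iint_{Z\cap\{|y|<\delta_n\}}|\partial_xw_n|\le\frac{C\gamma_n^{1/2}}{\delta_n}\Big(\iint_{Z\cap\{|y|<\delta_n\}}\delta_n\hat F_{xx}\Big)^{1/2}\le C\gamma_n^{1/2}\to0 .
$$

By Fubini we can choose three segments crossing $Z$ along which the variation of $w_n$ tends to zero. One is horizontal, at a height $|y_n|<\delta_n$. The other two are vertical, at abscissae in $[\varepsilon/8,\varepsilon/4]$ and $[-\varepsilon/4,-\varepsilon/8]$. The mean of $w_n=\partial_x\hat h_n$ on the horizontal segment tends to zero, because $h_n\to0$. Hence $w_n\to0$ uniformly on the union of the three segments.

This union separates fixed neighbourhoods of the four midpoints of the sides of $Z$ from one another. By (5.1), for large $n$ the set $\{|w_n|>\theta\}$ meets $\partial Z$ only in those neighbourhoods. This proves the claim.

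**Step 5: conclusion.** Suppose that, along a subsequence, $|w_n(z_n)|>\theta$ for points $z_n$ in a fixed compact set. Fix a much larger ball $B$. By the maximum principle there is a path in $\overline B\cap\{|w_n|>\theta\}$ from $z_n$ to $\partial B$.

Remove from $N$ the interiors of the squares of Step 4. By (C1), what remains is a locally finite disjoint union of compact pieces of diameter at most $5\pi/2$. Take thin disjoint neighbourhoods of these pieces. By (5.1), for large $n$ the path lies in the union of these neighbourhoods and the squares.

Since $B$ is large, the path must pass from one neighbourhood to another. To do so it must cross a square between two different sides. This contradicts Step 4, as only finitely many squares meet $\overline B$.

Thus $X_n\to0$ locally uniformly, contradicting $\omega_{X_n}(v)>1/2$. ∎

## 6. Immersed discs with Gauss map $\nu$

Fix $\delta$ and $F\in\mathcal F_\delta$ for which Propositions 5 and 6 both apply. From now on constants may depend on $F$.

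### The conformal structure

Give $\mathbb S^2$ the conformal structure of the metric $\Psi$, and give $\Sigma$ the complex structure that makes $\nu$ holomorphic. We use Ahlfors' five islands theorem in the following form [B].

> Fix five Jordan domains in the Riemann sphere with disjoint closures. Consider the meromorphic functions on a plane domain that map no subdomain conformally onto any of the five. These functions form a normal family, and if the domain is $\mathbb C$ they are constant.

By (C1), $\nu$ has this property for the interiors of the $D_j$. So the simply connected surface $\Sigma$ is conformally the unit disc $\mathbb D$. Choose its coordinate $\zeta$ so that $0$ is a node. Put $\rho=(1-|\zeta|^2)^{-1}$. From now on "hyperbolic" refers to the metric $2\rho|d\zeta|$.

The compositions of $\nu$ with the automorphisms of $\mathbb D$ form a normal family. Marty's criterion gives
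$$
|d\nu|_{\rm hyp}\le C. \tag{6.1}
$$
Also, with $R$ as in Proposition 6,
$$
\operatorname{diam}_{\rm hyp}B_R(v)\le C\quad\text{for all nodes }v. \tag{6.2}
$$
Indeed, by the Schwarz lemma this diameter is at most the diameter of $B_R(v)$ in the Poincaré metric of $B_{R+1}(v)$. By (C3) the latter takes finitely many values.

### A Weierstrass representation

Let $E\subset\mathbb S^2\times\mathbb C^3$ be the complex line bundle spanned by the round gradients $\nabla z$ of local holomorphic coordinates $z$. Give it the induced Hermitian connection. Define a unit section $\mathbf e$ of $\nu^*E$ by parallel transport along the rays from $0$.

By (6.1), the curvature of $\nu^*E$ is bounded in the hyperbolic metric. So at hyperbolic distance $t$ from $0$, the connection form in this frame has norm at most $C(\cosh t-1)/\sinh t\le C$. The part of $d\mathbf e$ orthogonal to $E$ is bounded by $C|d\nu|$. Hence $|d\mathbf e|_{\rm hyp}\le C$.

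The vectors $\mathbf e,\bar{\mathbf e}$ form a basis of $\nu^\perp\otimes\mathbb C$, which is uniformly nondegenerate by compactness of $\mathbb S^2$. For the complex bilinear product we have $\mathbf e\cdot\nu=0$. Since $\nu$ is holomorphic, also $\mathbf e\cdot\nu_{\bar\zeta}=0$. Therefore $\mathbf e_{\bar\zeta}\cdot\nu=0$. So $\mathbf w=\rho\,\mathbf e$ satisfies
$$
\mathbf w_{\bar\zeta}=a\mathbf w+b\bar{\mathbf w},\qquad |a|+|b|\le C\rho,
$$
for smooth functions $a$ and $b$.

The form $\operatorname{Re}(f\mathbf w\,d\zeta)$ is closed exactly when $(f\mathbf w)_{\bar\zeta}$ is real, that is, when
$$
f_{\bar\zeta}+af=\bar b\bar f. \tag{6.3}
$$
Let $f$ be a smooth nowhere vanishing solution on $\mathbb D_r=\{|\zeta|<r\}$, and put
$$
X(\zeta)=\int_0^\zeta\operatorname{Re}(f\mathbf w\,d\zeta).
$$
Then
$$
c|f|\le|dX(e)|\le C|f|\quad\text{for every hyperbolic unit vector }e. \tag{6.4}
$$
So $X$ is a smooth immersion with unit normal $\nu$, including at the branch points of $\nu$.

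Away from those points, $dX=\operatorname{Re}(\phi\,\nabla z\,dz)$ for some function $\phi$. So $A^{-1}$ is the quadratic form $\operatorname{Re}(\phi\,dz^2)$, which is trace free with respect to $\Psi$. By continuity $X$ is $F$-minimal everywhere. By Proposition 5 it is stable.

Finally, $X_\zeta=\frac12f\mathbf w$ and (6.3) give
$$
X_{\zeta\bar\zeta}=2\operatorname{Re}\big(\bar b\,(\bar f/f)\,X_\zeta\big).
$$
In the hyperbolic metric this is a Laplace equation with bounded drift. By (6.1), the ball $B_2(v)$ contains a hyperbolic ball of fixed radius about each point of $B_1(v)$. So the interior gradient estimate yields
$$
\sup_{B_1(v)}|f|\le C\,\omega_X(v)\qquad\text{whenever }\overline{B_2(v)}\subset\mathbb D_r. \tag{6.5}
$$

### Solutions of unit size near the boundary

The existence part of the next lemma is the classical similarity principle argument of Bers and Vekua [V].

**Lemma 7.** *For each $r\in(3/4,1)$, equation (6.3) has a smooth nowhere vanishing solution $f_r$ on $\mathbb D_r$ with*
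$$
\big|\log|f_r(\zeta)|\big|\le C\,\frac{1-|\zeta|}{1-r}, \tag{6.6}
$$
*where $C$ does not depend on $r$.*

*Proof.* For bounded $\phi$ put
$$
\mathcal K\phi(\zeta)=\frac1\pi\iint_{\mathbb D_r}\Big(\frac{\phi(w)}{\zeta-w}-\frac{\zeta\,\overline{\phi(w)}}{r^2-\zeta\bar w}\Big)\,d^2w .
$$
The first term is the Cauchy transform, and the second is its holomorphic reflection in $\partial\mathbb D_r$. So $(\mathcal K\phi)_{\bar\zeta}=\phi$, and $\mathcal K$ is bounded from $L^\infty$ to $C^{1/2}(\overline{\mathbb D}_r)$.

Since $|e^{\bar s-s}|=1$, the continuous map $s\mapsto\mathcal K(-a+\bar b\,e^{\bar s-s})$ sends $C(\overline{\mathbb D}_r)$ into a compact subset of itself. By Schauder's theorem it has a fixed point $s$. By elliptic regularity $s$ is smooth in $\mathbb D_r$, and $f_r=e^s$ solves (6.3).

Taking real parts in the formula for $\mathcal K$ gives
$$
|\operatorname{Re}s(\zeta)|\le C\iint_{\mathbb D_r}\frac{r^2-|\zeta|^2}{|\zeta-w|\,|r^2-\bar\zeta w|}\,\frac{d^2w}{1-|w|}.
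$$
Put $t=r-|\zeta|$ and $\lambda=1-r$. Then $|r^2-\bar\zeta w|\ge r\max(t,|\zeta-w|)$ and $1-|w|\ge\lambda$. So the region $|\zeta-w|\le\lambda$ contributes at most $C$.

For $k\ge0$, polar coordinates about $0$ give
$$
\iint_{\mathbb D_r\cap\{|\zeta-w|\le2^{k+1}\lambda\}}\frac{d^2w}{1-|w|}\le C(k+1)2^k\lambda .
$$
So the region $2^k\lambda\le|\zeta-w|\le2^{k+1}\lambda$ contributes at most $C(k+1)2^{-k}t/\lambda$. Summing over $k$ gives $|\operatorname{Re}s|\le C(1+t/\lambda)$, which is (6.6). ∎

Let $X_r:\mathbb D_r\to\mathbb R^3$ be the stable $F$-minimal immersion defined by $f_r$.

**Lemma 8.** *As $r\to1$, both $f_r$ and $X_r$ tend to zero locally uniformly on $\mathbb D$.*

*Proof.* Consider the finitely many nodes $v$ with $\overline{B_2(v)}\subset\mathbb D_r$. Call such a node *interior* if $B_R(v)\subset\mathbb D_r$.

Suppose $v$ is not interior. By (6.2), the hyperbolic convex hull of $B_2(v)$ has bounded diameter and lies within bounded hyperbolic distance of $\partial\mathbb D_r$. On this hull $|f_r|\le C$ by (6.6). So $\omega_{X_r}(v)\le C$ by (6.4), with $C$ independent of $r$.

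By Proposition 6, the maximum of $\omega_{X_r}$ is not attained at an interior node. Hence $\omega_{X_r}\le C$ at all the nodes considered. Applying Proposition 6 $k$ times gives
$$
\omega_{X_r}(v)\le C2^{-k}\qquad\text{whenever }B_{kR}(v)\subset\mathbb D_r .
$$
Since $d$ is proper, $\omega_{X_r}(v)\to0$ for each fixed node $v$. The lemma follows from (6.5), (6.4) and $X_r(0)=0$. ∎

## 7. Proofs of the main results

By ellipticity, (1.1) implies
$$
\int|A|^2u^2\le C\int|\nabla u|^2 \tag{7.1}
$$
on every stable $F$-minimal surface, in the induced metric.

**Proof of Theorem 1(b).** The annulus $\{2r-1<|\zeta|<r\}$ has hyperbolic width bounded below. On it, (6.6) gives $c\le|f_r|\le C$. By (6.1) and (6.4), the metric induced by $X_r$ is uniformly comparable to the hyperbolic metric there, and $|A|\le C$.

Let $z$ lie on the middle circle $|\zeta|=(3r-1)/2$. There is $c_1>0$, independent of $r$ and $z$, with two properties. The closed intrinsic ball of radius $4c_1$ about $z$ lies in the annulus, and $|X_r-X_r(z)|\ge2c_1$ on its boundary. The second property holds because geodesics in the annulus are space curves of bounded curvature.

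It follows that the component of $\{|X_r|<c_1\}$ containing $0$ does not meet the middle circle. If it contained such a point $z$, it could not cross the boundary of that ball, and so it could not contain $0$.

Choose a regular value $c_r\in(c_1/2,c_1)$ of $|X_r|$. Let $\Omega_r$ be the component of $\{|X_r|<c_r\}$ containing $0$. It is a smooth relatively compact domain in $\mathbb D_r$. By the maximum principle for linear functions of $X_r$, it has no holes. Thus $X_r/c_r$ is a stable $F$-minimal immersion of the closed disc $\overline\Omega_r$ into the unit ball, with boundary on the unit sphere.

Since $0$ is a node, $d\nu(0)\ne0$. By (6.4) and Lemma 8,
$$
|A|(0)\ge c/|f_r(0)|\to\infty\qquad\text{as }r\to1 .
$$

Fix $t\in(0,1)$. By Lemma 8, every compact subset of $\Sigma$ eventually lies in $\Omega_r\cap\{|X_r/c_r|<t/2\}$. We have $|A|^2\ge2|\det A|$, and $(\Sigma,\nu^*g)$ has infinite area. So the integral of $|A|^2$ over this set tends to infinity. Applying (7.1) with an ambient radial cutoff shows that the area of $\Omega_r\cap\{|X_r/c_r|<t\}$ tends to infinity. ∎

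**Proof of Theorem 1(a).** We apply the standard point-picking argument to the discs $X_k$ of part (b). Let $z_k$ maximize $|A_k|(1-|X_k|)$. The maximum tends to infinity. Put
$$
Y_k=|A_k|(z_k)\,\big(X_k-X_k(z_k)\big).
$$
These immersions are stable and $F$-minimal. They satisfy $|A|(z_k)=1$, and $|A|\le2$ on relatively compact intrinsic balls about $z_k$ whose radii tend to infinity. Elliptic estimates for local graphs bound all derivatives of $A$.

An $F$-minimal surface has Gauss curvature $K\le0$, so $\exp_{z_k}$ has no conjugate points. A subsequence of $Y_k\circ\exp_{z_k}$ therefore converges smoothly on compact sets to a complete $F$-minimal immersion $Y:\mathbb R^2\to\mathbb R^3$. It satisfies $|A|\le2$ and $|A|(0)=1$.

By stability, each $Y_k$ carries a positive Jacobi field, as in [FS]. Pull it back by $\exp_{z_k}$ and normalize it to equal $1$ at the origin. By the Harnack inequality, a subsequence converges to a positive Jacobi field on $Y$. Hence $Y$ is stable.

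It remains to estimate the area growth. Let $\ell(r)$ be the length of the geodesic circle of radius $r$ about $0$, and let $\kappa(r)$ be the integral of $|K|$ over the disc it bounds. By Gauss–Bonnet, $\ell'=2\pi+\kappa$. So $\ell'$ is nondecreasing and $\ell(r)\le r\ell'(r)$. Since $K(0)<0$, we have $\kappa(r)\ge c\,\ell'(r)$ for $r\ge1$.

Apply (7.1) with the logarithmic cutoff between the radii $r\ge1$ and $\Lambda r$:
$$
c\,\ell'(r)\le\kappa(r)\le\frac C{(\log\Lambda)^2}\int_r^{\Lambda r}\frac{\ell(s)}{s^2}\,ds\le\frac{C\,\ell'(\Lambda r)}{\log\Lambda}.
$$
For a large fixed $\Lambda$ this gives $\ell'(\Lambda r)\ge2\ell'(r)$. Hence $\ell'(r)\ge cr^\alpha$ with $\alpha=\log2/\log\Lambda$. Integrating twice gives the area bound. ∎

**Proof of Corollary 2.** Let $Y$ be the surface of Theorem 1(a) for $F_\delta$. On $\mathbb R^3\times\mathbb R^{n-2}$ put
$$
\tilde F(\nu,\nu')=\sum_{i=1}^3\big(F^i(\nu)^2+|\nu'|^2\big)^{1/2}.
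$$
This is a sum of Euclidean norms, so it is even, real-analytic and elliptic. At $\nu'=0$ its Hessian is block diagonal, with first block $D^2F_\delta$. Hence $Y\times\mathbb R^{n-2}$ is $\tilde F$-minimal. Its second variation is at least the integral over $\mathbb R^{n-2}$ of the second variations of the slices, so it is stable. Its intrinsic balls of large radius $r$ have volume at least $cr^{2+\alpha}\,r^{n-2}$. ∎
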